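\documentclass[11pt,a4paper]{article}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\dd}{\mathrm{d}}
\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\MA}{\operatorname{MA}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\K}{\mathcal K}
\newcommand{\eps}{\varepsilon}

\title{Weyl-type upper bounds for Laplace eigenvalues\\ in arbitrary K\"ahler classes}
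\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\vspace{-3em}

\begin{abstract}
We prove that every K\"ahler metric of volume $V$ on a compact complex
$n$-fold satisfies $\lambda_k\leq Cn\bigl(\tau+(k/V)^{1/n}\bigr)$, where
$C$ is an absolute constant and $\tau$ is a nef threshold of the
K\"ahler class. This settles a question of Kokarev on all compact K\"ahler
manifolds. We also show that the supremum of $\lambda_k\Area$ on the
orientable surface of genus $\gamma$ is asymptotic to $\pi\gamma$ as
$\gamma\to\infty$.
\end{abstract}

\section{Introduction}\label{sec:introduction}

Weyl's law says that the $k$th Laplace eigenvalue of a closed Riemannian
manifold of real dimension $m$ and volume $V$ is eventually comparable to
$(k/V)^{\frac2m}$. One would like an upper bound of this size that is valid for all
$k$ and for a large family of metrics at once. The classical way to get
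one is to restrict the curvature. Buser \cite{Buser} and Li and Yau
\cite{LY80} showed that the pointwise condition $\Ric_g\geq-\tau g$, with
$\tau\geq0$, implies
\begin{equation}\label{eq:buser}
\lambda_k\leq C(m)\left(\tau+(k/V)^{\frac2m}\right).
\end{equation}

On surfaces the topology can take the place of the curvature. Let
$\Lambda_k(\gamma)$ be the supremum of $\lambda_k\Area$ over all metrics
on the closed orientable surface of genus $\gamma$. Hersch \cite{Hersch}
found that $\Lambda_1(0)=8\pi$, and Yang and Yau \cite{YY} bounded
$\Lambda_1(\gamma)$ linearly in $\gamma$. Korevaar \cite{K93} obtained
$\Lambda_k(\gamma)\leq C(\gamma+1)k$, which Hassannezhad \cite{Has}
improved to $C(\gamma+k)$. In large genus, after work of Karpukhin and
Vinokurov \cite{KV}, Ros \cite{Ros} proved
$\limsup\Lambda_1(\gamma)/\gamma\leq4(3-\sqrt5)\pi\approx3.056\pi$. The
hyperbolic surfaces of Hide and Magee \cite{HM} give the lower bound $\pi$.

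In higher complex dimension one lets the metric vary in a K\"ahler class.
Bourguignon, Li, and Yau \cite{BLY} bounded $\lambda_1$ on each K\"ahler
class of a projective manifold. In response to a question of Yau \cite{Y},
Kokarev \cite{K20} proved a bound linear in $k$ for manifolds with a
nonconstant holomorphic map to $\CP^N$. He then asked whether the
eigenvalues are bounded on every K\"ahler class of every compact K\"ahler
manifold, and whether there are bounds with the Weyl growth
$k^{\frac1n}$ in complex dimension $n$.

The closest predecessor of this paper is the recent work of Yuan
\cite{Yuan}. Yuan answered the first question by proving
$\lambda_k\leq C(M,J,\alpha)(k+1)$ on any K\"ahler class $\alpha$. Given a
holomorphic map to $\CP^N$ with $d$-dimensional image, Yuan also obtained
the growth $k^{\frac1d}$, which answers the second question in the
projective case. That argument counts holomorphic sections of line
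bundles. It does not reach the exponent $\frac1n$ on any nonprojective K\"ahler
manifold, and on a very general complex torus or K3 surface only the linear
bound remains.

Here we answer the second question in full. We show moreover that
\eqref{eq:buser} itself holds for every K\"ahler metric, with the Ricci
lower bound assumed only \emph{in cohomology}. Thus the constant no longer
depends on the manifold, and the coefficient of $(k/V)^{\frac1n}$ is within
an absolute factor of Weyl's in all dimensions. This goes beyond
\cite{K20,Yuan} for projective manifolds as well. In complex dimension one
the method closes the gap between the bounds of Ros and of Hide and Magee.

\medskip

We use the following notation. All manifolds are connected and have no
boundary. Eigenvalues are listed with multiplicity as
$0=\lambda_0<\lambda_1\leq\lambda_2\leq\cdots$. If $\alpha$ is a K\"ahler
class on a compact complex $n$-fold $M$, then $\K_\alpha$ is the set of
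K\"ahler forms in $\alpha$, and
\[
V_\alpha=\int_M\frac{\alpha^n}{n!},\qquad
\tau_\alpha=\min\{t\geq0:\ 2\pi c_1(M)+t\alpha\text{ is nef}\}.
\]
A class is nef if it lies in the closure of the K\"ahler cone, so
$\tau_\alpha$ is always finite. A Hermitian form $\omega$ on $M$ is
Gauduchon if $\partial\bar\partial\omega^{n-1}=0$. Given such a form, a
dominant meromorphic map $\Phi:M\dashrightarrow Y$ to a compact K\"ahler
manifold, and a K\"ahler class $\beta$ on $Y$, put
\[
c_\Phi(\beta)=n\,\frac{\int_M\Phi^*\theta\wedge\omega^{n-1}}{\int_M\omega^n},
\qquad\theta\in\K_\beta .
\]
On a resolution of $\Phi$ the integrand is smooth, and the
$\partial\bar\partial$-lemma on $Y$ and Stokes' theorem show that
$c_\Phi(\beta)$ does not depend on $\theta$. Our results are as follows.

\begin{theorem}\label{thm:main}
For each $\eps>0$ there is a constant $C_\eps$, depending on $\eps$ alone,
with the following property. If $\alpha$ is a K\"ahler class on a compact
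complex manifold $M$ of complex dimension $n\geq1$, then
\[
\sup_{\omega\in\K_\alpha}\lambda_k(M,\omega)
\leq n\left[\Bigl(\frac12+\eps\Bigr)\tau_\alpha
+C_\eps\Bigl(\frac{k}{V_\alpha}\Bigr)^{\frac1n}\right]
\]
for all $k\geq1$.
\end{theorem}

The number $\frac12$ cannot be replaced by a smaller one; see
Remark~\ref{rem:sharp}. Theorem~\ref{thm:main} is the case
$\Phi=\mathrm{id}$ of the next statement, in which $M$ need not be K\"ahler
and $Y$ need not be projective.

\begin{theorem}\label{thm:map}
Let $\omega$ be a Gauduchon metric on a compact complex manifold $M$. Let
$\Phi:M\dashrightarrow Y$ be a dominant meromorphic map to a compact
K\"ahler manifold of complex dimension $d\geq1$, and let $\beta$ be a
K\"ahler class on $Y$. Then
\[
\lambda_k(M,\omega)\leq c_\Phi(\beta)\left[\Bigl(\frac12+\eps\Bigr)\tau_\beta
+C_\eps\Bigl(\frac{k}{V_\beta}\Bigr)^{\frac1d}\right]
\]
for all $k\geq1$ and $\eps>0$, where $C_\eps$ depends on $\eps$ alone.
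\end{theorem}

\begin{theorem}\label{thm:surface}
For each $\eps>0$ there is a constant $C'_\eps$ such that
\[
\Lambda_k(\gamma)\leq(1+\eps)\pi(\gamma-1)+C'_\eps k
\]
for all $\gamma\geq1$ and $k\geq1$. Moreover,
$\lim_{\gamma\to\infty}\Lambda_k(\gamma)/\gamma=\pi$ for every $k\geq1$.
\end{theorem}

When the first Chern class has a sign, the bounds take a particularly simple form.

\begin{corollary}\label{cor:sign}
There is an absolute constant $C$ such that the following holds for every
compact K\"ahler $n$-fold $(M,\omega)$ of volume $V$ and every $k\geq1$.
\begin{enumerate}[label=\textup{(\roman*)},nosep]
\item If $c_1(M)$ is nef, for instance if $M$ is a torus, a Calabi--Yau
manifold or a Fano manifold, then $\lambda_k\leq Cn(k/V)^{\frac1n}$.
\item If $-c_1(M)$ is nef and $\bar S$ is the mean scalar curvature of
$\omega$, then $\lambda_k\leq C\bigl(|\bar S|+n(k/V)^{\frac1n}\bigr)$.
\end{enumerate}
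\end{corollary}

The linear bound in \cite{Yuan} uses test functions built from one fixed
reference metric. We choose the reference metric according to the volume
measure of $\omega$. The main step is Proposition~\ref{prop:spread}: for any
smooth positive probability measure, a sufficiently large K\"ahler class contains a metric
with Ricci curvature at least $-1$ in which no ball of fixed radius carries
much mass. This replaces the balancing by projective transformations in
\cite{Hersch,BLY}, and it needs no line bundle.

\section{Preparations in K\"ahler and comparison geometry}

Let $Y$ be a compact K\"ahler manifold of complex dimension $d\geq1$. A
K\"ahler form $\theta$ has Riemannian metric $g_\theta=\theta(\cdot,J\cdot)$
and volume form $\dd v_\theta=\theta^d/d!$. We write
$\Delta=\operatorname{div}\nabla$, so that
$\Box_\theta u:=\tr_\theta\ddb u=\frac12\Delta u$. The Ricci form of a smooth
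positive volume form $\Omega$ is $\Ric\Omega=-\ddb\log\Omega\in2\pi c_1(Y)$,
and $\Ric\theta=\Ric(\theta^d)$.

Fix a K\"ahler class $\beta$ and a form $\theta_0\in\K_\beta$. Put
$V_0=\int_Y\theta_0^d$ and $\theta_u=\theta_0+\ddb u$, and let $\mathcal H$ be
the set of smooth $u$ with $\theta_u>0$. For $u\in\mathcal H$ define
\[
\MA(u)=\frac{\theta_u^d}{V_0},\qquad
E(u)=\frac1{(d+1)V_0}\sum_{i=0}^d\int_Yu\,\theta_u^i\wedge\theta_0^{d-i}.
\]
We rely on the following known results.

\begin{theorem}\label{thm:ma}
Let $\Omega$ be a smooth positive volume form on $Y$ and let $A>0$.
\begin{enumerate}[label=\textup{(\alph*)},nosep]
\item \textup{(Aubin, Yau \cite{Aubin,Yau78})} The equation
$\MA(u)=e^u\Omega$ has a solution in $\mathcal H$. If $\int_Y\Omega=1$, so
does the equation $\MA(u)=\Omega$.
\item \textup{(Guedj, Zeriahi \cite{GZ,Z})} For each $p>0$, the integral
$\int_Ye^{-pu}\Omega$ is bounded on
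$\{u\in\mathcal H:\sup u=0,\ E(u)\geq-A\}$.
\item \textup{(Ko{\l}odziej \cite{Kol}; see also \cite{DDGHKZ})} The set
$\{u\in\mathcal H:\sup u=0,\ \|\MA(u)/\Omega\|_{L^2(\Omega)}\leq A\}$ is
bounded in a H\"older space $C^{\kappa}(Y)$ with $\kappa>0$.
\end{enumerate}
\end{theorem}

Part (b) is the uniform Skoda theorem of \cite{Z}. It applies because the
$L^1$-closure of the set in question is compact and consists of functions of
finite energy, whose Lelong numbers vanish by \cite{GZ}.

It is well known that part (a) converts positivity of a cohomology class into
a Ricci lower bound; see \cite{DPS}. In the next lemma we also control where
the excess Ricci curvature lies. The proof is an iteration with a monotone
functional, in the spirit of the Ricci iteration \cite{Rub}.

\begin{lemma}\label{lem:system}
Let $0<\delta<1$, and assume that $2\pi c_1(Y)+(1-\delta)\beta$ is a K\"ahler
class. Let $\mu$ be a smooth positive volume form with $\int_Y\mu=1$. Then
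there are $\theta,\eta\in\K_\beta$ and a smooth function $f>0$ such that
\begin{equation}\label{eq:system}
\Ric\theta+\theta\geq\delta\eta,\qquad
\eta^d\geq\tfrac12f\,\theta^d,\qquad
f-\Box_\theta f=V_\beta\,\frac{\mu}{\dd v_\theta}.
\end{equation}
\end{lemma}

\begin{proof}
By the $\partial\bar\partial$-lemma there is a smooth positive volume form
$\Omega$ of total mass one with $\Ric\Omega+(1-\delta)\theta_0>0$. Set $w_0=0$.
Given $w_j\in\mathcal H$, define successively $\psi_j\in\mathcal H$,
$f_j\in C^\infty(Y)$ and $w_{j+1}\in\mathcal H$ by
\begin{equation}\label{eq:iteration}
\MA(\psi_j)=e^{\psi_j-\delta w_j}\Omega,\qquad
f_j-\Box_jf_j=\frac{\mu}{\MA(\psi_j)},\qquad
\MA(w_{j+1})=f_j\MA(\psi_j),
\end{equation}
where $\Box_j=\Box_{\theta_{\psi_j}}$ and $\sup w_{j+1}=0$. The maximum principle gives
\begin{equation}\label{eq:maxf}
0<\min_Y\frac{\mu}{\MA(\psi_j)}\leq f_j\leq\max_Y\frac{\mu}{\MA(\psi_j)},
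\end{equation}
and $\int_Yf_j\MA(\psi_j)=1$. Hence the first and third equations are
solvable by Theorem~\ref{thm:ma}(a). The first equation implies
\begin{equation}\label{eq:ricci}
\Ric\theta_{\psi_j}
=\Ric\Omega+(1-\delta)\theta_0-\theta_{\psi_j}+\delta\theta_{w_j}
\geq-\theta_{\psi_j}+\delta\theta_{w_j}.
\end{equation}
Write $\MA(w_j)=h_j\Omega$. It is enough to find one $j$ with
$h_j\geq\frac12h_{j+1}$ on $Y$, since then
$(\theta,\eta,f)=(\theta_{\psi_j},\theta_{w_j},f_j)$ satisfies \eqref{eq:system}.

Below, $K$ stands for positive constants independent of $j$. They may depend on
$Y,\theta_0,\Omega,\mu$ and $\delta$, which is harmless because none of them
appears in \eqref{eq:system}. By Green's formula for $\theta_0$,
\begin{equation}\label{eq:green}
\sup_Yu\leq\int_Yu\,\mu+K,\qquad\sup_Yu\leq\int_Yu\,\Omega+K
\qquad(u\in\mathcal H).
\end{equation}

\emph{Step 1: monotonicity.} Put $v_j=w_{j+1}-w_j$ and
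\[
S_j=\sum_{i=0}^{d-1}\theta_{w_j}^i\wedge\theta_{w_{j+1}}^{d-1-i},\qquad
I_j=\frac1{V_0}\int_Y\sqrt{-1}\partial v_j\wedge\bar\partial v_j\wedge S_j\geq0.
\]
The difference $E(w_{j+1})-E(w_j)$ is the arithmetic mean of the numbers
$a_i=V_0^{-1}\int_Yv_j\,\theta_{w_j}^i\wedge\theta_{w_{j+1}}^{d-i}$,
$0\leq i\leq d$. Integration by parts shows that $a_0\leq\cdots\leq a_d$ and
$a_d-a_0=I_j$. Therefore
\begin{equation}\label{eq:energy}
E(w_{j+1})-E(w_j)\geq\int_Yv_j\MA(w_{j+1})+\frac{I_j}{d+1}.
\end{equation}
Let $\phi=\psi_{j+1}-\psi_j$. Since $\log\det P\leq\tr P-d$ for a positive
Hermitian $d\times d$ matrix $P$,
\[
\phi-\delta v_j=\log\frac{\MA(\psi_{j+1})}{\MA(\psi_j)}\leq\Box_j\phi.
\]
The operator $\Box_j$ is symmetric with respect to $\MA(\psi_j)$, so
\eqref{eq:iteration} gives
\[
\int_Y\phi\,\mu=\int_Y(\phi-\Box_j\phi)f_j\MA(\psi_j)
\leq\delta\int_Yv_j\MA(w_{j+1}).
\]
Combining this with \eqref{eq:energy}, we see that
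$\mathcal F_j=\delta E(w_j)-\int_Y\psi_j\,\mu$ satisfies
\begin{equation}\label{eq:monotone}
\mathcal F_{j+1}-\mathcal F_j\geq\frac{\delta}{d+1}I_j.
\end{equation}

\emph{Step 2: energy bounds.} At a minimum point of $\psi_j-\delta w_j$ we have
$\theta_{\psi_j}\geq(1-\delta)\theta_0+\delta\theta_{w_j}\geq(1-\delta)\theta_0$.
The first equation in \eqref{eq:iteration} then gives
\begin{equation}\label{eq:lower}
\psi_j-\delta w_j\geq-K\quad\text{on }Y.
\end{equation}
By \eqref{eq:green}, $\int_Y\psi_j\,\mu\geq-K$. Thus
$\mathcal F_0\leq\mathcal F_j\leq\delta E(w_j)+K\leq K$, where the last step
uses $w_j\leq0$. In view of \eqref{eq:monotone},
\begin{equation}\label{eq:limit}
E(w_j)\geq-K,\qquad\lim_{j\to\infty}I_j=0.
\end{equation}

\emph{Step 3: equicontinuity.} We have
$\int_Ye^{\psi_j}\Omega\leq\int_Y\MA(\psi_j)=1$. Jensen's inequality and
\eqref{eq:green} give $\sup\psi_j\leq K$, while \eqref{eq:lower} gives
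$\sup\psi_j\geq-K$. Also $f_j\leq K$, by \eqref{eq:maxf} and \eqref{eq:lower}.
It follows that both $\MA(\psi_j)/\Omega$ and $\MA(w_{j+1})/\Omega$ are at most
$Ke^{-\delta w_j}$. This function is bounded in $L^2(\Omega)$ by
\eqref{eq:limit} and Theorem~\ref{thm:ma}(b). By Theorem~\ref{thm:ma}(c), the
sequences $\psi_j$ and $w_j$ are bounded in $C^\kappa(Y)$. In particular,
using \eqref{eq:maxf} again,
\begin{equation}\label{eq:twosided}
K^{-1}\Omega\leq\MA(\psi_j)\leq K\Omega,\qquad K^{-1}\leq f_j\leq K.
\end{equation}

Let $T_j=\tr_{\theta_{\psi_j}}\theta_0$. By \eqref{eq:ricci} and the Chern--Lu
inequality \cite{Lu}, $\Box_j\log T_j\geq-1-bT_j$, where $b\geq0$ depends only
on the curvature of $\theta_0$. As $\Box_j\psi_j=d-T_j$,
\[
\Box_j\bigl(\log T_j-(b+1)\psi_j\bigr)\geq T_j-1-(b+1)d.
\]
The maximum principle and the bound on $\psi_j$ give $T_j\leq K$. Together
with \eqref{eq:twosided}, this yields
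$K^{-1}\theta_0\leq\theta_{\psi_j}\leq K\theta_0$. In fixed holomorphic charts
the operators $\Box_j$ are therefore uniformly elliptic, without lower order
terms, and both $f_j$ and $\Box_jf_j$ are uniformly bounded. The
Krylov--Safonov estimate \cite[Corollary 9.24]{GT} bounds $f_j$ in a H\"older
space. Consequently the functions $h_{j+1}=f_je^{\psi_j-\delta w_j}$ are
equicontinuous and lie between $K^{-1}$ and $K$.

\emph{Step 4: conclusion.} Let $\chi$ be a smooth real function, and choose $K_\chi$ with
$\sqrt{-1}\partial\chi\wedge\bar\partial\chi\leq K_\chi\theta_0$. We have
$(h_{j+1}-h_j)\Omega=V_0^{-1}\ddb v_j\wedge S_j$ and
$V_0^{-1}\int_Y\theta_0\wedge S_j=d$. Integration by parts and the
Cauchy--Schwarz inequality give
\[
\Bigl|\int_Y\chi\,(h_{j+1}-h_j)\,\Omega\Bigr|^2\leq d\,K_\chi I_j\longrightarrow0.
\]
So $h_{j+1}-h_j\to0$ as distributions, and by Step 3 and the Arzel\`a--Ascoli
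theorem the convergence is uniform. Since $h_{j+1}\geq K^{-1}$, we obtain
$h_j\geq\frac12h_{j+1}$ for all large $j$.
\end{proof}

In the rest of this section $(Y,g)$ is any closed Riemannian manifold of real
dimension $m\geq2$ with $\Ric_g\geq-g$. Its distance, open balls and volume
measure are denoted by $\rho$, $B(x,R)$ and $\dd v$.

The following lemma is a local, non-sharp counterpart of Kwong's bound for the
volume of a manifold of positive Ricci curvature in terms of $\det\Ric$
\cite{Kwong}. As there, the determinant arises by averaging over the geodesic flow.

\begin{lemma}\label{lem:det}
Let $A$ be a continuous positive definite symmetric $2$-tensor with
$A\leq\Ric_g+g$. Then, for all $x\in Y$ and $R>0$,
\[
\Vol B(x,R)\cdot\inf_{B(x,2R)}\sqrt{\det\nolimits_gA}\leq e^{12m+6R^2}.
\]
\end{lemma}

\begin{proof}
Write $B=B(x,R)$. Let $U\subset TY$ be the set of vectors $\xi$ such that the
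geodesic $\sigma_\xi(t)=\exp(t\xi)$, $0\leq t\leq1$, has both endpoints in $B$
and does not reach the cut locus of $\sigma_\xi(0)$. For $\xi\in U$ this
geodesic is minimizing, so $|\xi|<2R$ and $\sigma_\xi([0,1])\subset B(x,2R)$.
By Bishop's comparison theorem and the inequality $\sinh s\leq se^{s^2/6}$, the
Jacobian of the exponential map at $\xi$ is at most $e^{|\xi|^2/6}$. For each
$y\in B$, the set $\exp_y(U\cap T_yY)$ has full measure in $B$. Hence the
Liouville measure $\mathcal L$ on $TY$ satisfies
\begin{equation}\label{eq:liouville}
\mathcal L(U)\geq e^{-\frac23R^2}(\Vol B)^2.
\end{equation}

Apply the second variation formula to the fields $\sin(\pi t)e_i(t)$, where
$e_1,\ldots,e_{m-1}$ are parallel, orthonormal and normal to $\sigma_\xi$. We get
\[
\int_0^1A(\dot\sigma_\xi,\dot\sigma_\xi)\,2\sin^2(\pi t)\,\dd t
\leq(m-1)\pi^2+|\xi|^2\leq\pi^2m+4R^2.
\]
Since $2\sin^2(\pi t)\,\dd t$ is a probability measure, Jensen's inequality gives
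\[
e^{-\pi^2m-4R^2}\leq\int_0^1e^{-A(\dot\sigma_\xi,\dot\sigma_\xi)}\,2\sin^2(\pi t)\,\dd t.
\]
Integrate over $U$. For each $t\in[0,1]$ the map $\xi\mapsto\dot\sigma_\xi(t)$ is
injective, preserves $\mathcal L$, and sends $U$ into $TY|_{B(x,2R)}$. Computing the
Gaussian integral in each tangent space, we find
\begin{equation}\label{eq:gaussian}
e^{-\pi^2m-4R^2}\mathcal L(U)\leq\pi^{\frac m2}\int_{B(x,2R)}\frac{\dd v}{\sqrt{\det_gA}}.
\end{equation}
Finally, the Bishop--Gromov inequality and $\sinh2s\leq2e^{s^2/2}\sinh s$ give
$\Vol B(x,2R)\leq2^me^{R^2/2}\Vol B$. The lemma now follows from
\eqref{eq:liouville} and \eqref{eq:gaussian}, because
$2\sqrt\pi\,e^{\pi^2}<e^{12}$ and $\frac23+4+\frac12<6$.
\end{proof}

Let $p_t(x,z)$ be the kernel of $P_t=e^{t\Delta}$. We recall a case of the
dimension-free Harnack inequality \cite{Wang}.

\begin{theorem}[Wang]\label{thm:wang}
If $\Ric_g\geq-g$, then for every continuous $u\geq0$, all $x,y\in Y$ and all $t>0$,
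\[
\bigl(P_tu(x)\bigr)^2\leq P_t(u^2)(y)\,\exp\Bigl(\frac{\rho(x,y)^2}{1-e^{-2t}}\Bigr).
\]
\end{theorem}

The estimates in the next lemma are standard. We prove them in order to keep track
of the dimension.

\begin{lemma}\label{lem:heat}
Let $x\in Y$ and $t,R>0$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\displaystyle\int_{Y\setminus B(x,R)}p_t(x,z)\,\dd v(z)\leq\frac{3m}{R^2}\bigl(e^{\frac{2t}3}-1\bigr)$.
\item If $\xi\in T_xY$ acts on the first variable, then
$\displaystyle\int_Y\bigl(\partial_\xi\sqrt{p_t}\bigr)^2(x,z)\,\dd v(z)\leq\frac{|\xi|^2}{4(1-e^{-2t})}$.
\item If $R^2\geq6m$, $\frac12\leq t\leq1$, $y\in B(x,2R)$ and $z\in B(x,R)$, then
$\displaystyle p_{2t}(y,z)\geq\frac{e^{-10R^2}}{16\Vol B(x,R)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $r=\rho(x,\cdot)$. Laplacian comparison and $s\coth s\leq1+s^2/3$ give
$\Delta r^2\leq2m+\frac23r^2$ in the sense of distributions. Thus
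$Q(t)=P_t(r^2)(x)$ satisfies $Q'\leq2m+\frac23Q$ and $Q(0)=0$. So
$Q(t)\leq3m(e^{2t/3}-1)$, and Chebyshev's inequality applies.

(ii) Abbreviate $p_x=p_t(x,\cdot)$. For $u=p_x/p_y$, both $P_tu(x)$ and
$P_t(u^2)(y)$ equal $\int_Yp_x^2/p_y\,\dd v$. Theorem~\ref{thm:wang} therefore gives
\begin{equation}\label{eq:chi}
1+\int_Y\frac{(p_x-p_y)^2}{p_y}\,\dd v=\int_Y\frac{p_x^2}{p_y}\,\dd v
\leq\exp\Bigl(\frac{\rho(x,y)^2}{1-e^{-2t}}\Bigr).
\end{equation}
Take $y=\exp_x(s\xi)$, subtract $1$, divide by $s^2$, and let $s\to0$.

(iii) Write $B=B(x,R)$. As $e^{2/3}<2$, part (i) gives
$\int_Bp_x\,\dd v\geq\frac12$. By H\"older's inequality with four equal exponents,
\[
\frac1{16}\leq\Bigl(\int_Bp_x\,\dd v\Bigr)^4
\leq\int_Y\frac{p_x^2}{p_y}\,\dd v\cdot\int_Y\frac{p_x^2}{p_z}\,\dd v
\cdot\int_Yp_yp_z\,\dd v\cdot\Vol B.
\]
Since $1-e^{-2t}>\frac12$, the first two factors are at most $e^{8R^2}$ and
$e^{2R^2}$ by \eqref{eq:chi}. The third is $p_{2t}(y,z)$.
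\end{proof}

\section{Weyl-type upper bound on general K\"ahler manifolds}

We begin by constructing the reference metric.

\begin{prop}\label{prop:spread}
Let $\beta$ be a K\"ahler class on a compact complex manifold $Y$ of complex
dimension $d\geq1$, and let $\mu$ be a smooth positive volume form of total mass one. If
$0<\delta<1$ and $q>\tau_\beta/(1-\delta)$, then there is
$\theta\in\K_{q\beta}$ with $\Ric\theta\geq-\theta$ whose balls satisfy
\[
\mu\bigl(B(x,R)\bigr)\leq\frac{e^{20R^2}}{(\delta q)^dV_\beta}
\]
for all $x\in Y$ and $R\geq\sqrt{12d}$.
\end{prop}

\begin{proof}
The class $2\pi c_1(Y)+(1-\delta)q\beta$ is the sum of a nef class and a
K\"ahler class, so it is K\"ahler. Let $\theta,\eta,f$ be given by
Lemma~\ref{lem:system} for the class $q\beta$. We use the lemmas above with
$g=g_\theta$ and $m=2d$. The last equation in \eqref{eq:system} means that
\[
f(y)=q^dV_\beta\int_Y\int_0^\infty4e^{-4t}p_{2t}(y,z)\,\dd t\,\dd\mu(z).
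\]
Keep only $z\in B=B(x,R)$ and $t\in[\frac12,1]$. Since
$e^{-2}-e^{-4}>\frac1{10}$, Lemma~\ref{lem:heat}(iii) gives
\[
f\geq\frac{q^dV_\beta\,\mu(B)\,e^{-10R^2}}{160\Vol B}\quad\text{on }B(x,2R).
\]
By \eqref{eq:system}, the tensor $A=\delta g_\eta$ satisfies $A\leq\Ric_g+g$ and
$\sqrt{\det_gA}=\delta^d\eta^d/\theta^d\geq\frac12\delta^df$. When these bounds
are inserted into Lemma~\ref{lem:det}, the factor $\Vol B$ cancels, and
\[
(\delta q)^dV_\beta\,\mu(B)\leq320\,e^{12m+16R^2}\leq e^{20R^2}.
\]
The last step uses $R^2\geq6m\geq12$.
\end{proof}

To pass to eigenvalues we average over a continuous family of test functions,
an idea that goes back at least to Kr\"oger \cite{Kro}.

\begin{lemma}\label{lem:average}
Let $M$ and $Y$ be closed Riemannian manifolds, let $\nu$ be the volume measure
of $M$ normalized to have mass one, and let $\Phi:M\to Y$ be measurable. Let
$F$ be a measurable real function on $M\times Y$ with $F(\cdot,z)\in H^1(M)$ for
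every $z$. Suppose that $k\geq1$, $R>0$ and $\delta>0$ satisfy the following.
\begin{enumerate}[label=\textup{(\alph*)},nosep]
\item For almost every $x\in M$, the measure $F(x,\cdot)^2\dd v$ has mass one on
$Y$ and mass at most $\delta$ outside $B(\Phi(x),R)$.
\item There is a measurable set $G\subset M$ with $\nu(G)\geq1-\delta$ such that
$G_z=G\cap\Phi^{-1}(B(z,R))$ has $\nu(G_z)\leq2\delta/k$ for every $z\in Y$.
\end{enumerate}
Then
\[
(1-8\delta)\,\lambda_k(M)\leq\int_M\int_Y|\dd_xF|^2\,\dd v\,\dd\nu.
\]
\end{lemma}

\begin{proof}
All norms are taken in $L^2(\nu\otimes\dd v)$, so $\|F\|=1$. Let
$\varphi_0,\ldots,\varphi_{k-1}$ be eigenfunctions for
$\lambda_0,\ldots,\lambda_{k-1}$, orthonormal in $L^2(\nu)$. Let $\Pi$ be the
orthogonal projection onto their span, acting in the variable $x$. Put
$F_1(x,z)=F(x,z)\mathbf 1_{G_z}(x)$. By (a) and (b), $\|F-F_1\|^2\leq2\delta$.
The Cauchy--Schwarz inequality gives
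\[
\|\Pi F_1\|^2=\sum_{i=0}^{k-1}\int_Y\Bigl(\int_{G_z}\varphi_iF(\cdot,z)\,\dd\nu\Bigr)^2\dd v(z)
\leq\frac{2\delta}k\sum_{i=0}^{k-1}\int_M\varphi_i^2\int_YF^2\,\dd v\,\dd\nu=2\delta.
\]
Hence $\|\Pi F\|\leq2\sqrt{2\delta}$ and $\|F-\Pi F\|^2\geq1-8\delta$. Expanding
each $F(\cdot,z)$ in eigenfunctions and integrating in $z$ shows that
$\lambda_k\|F-\Pi F\|^2\leq\|\dd_xF\|^2$.
\end{proof}

Our test functions are square roots of heat kernels. Their energy is governed
by the Fisher metric of the heat kernel, which Ge \cite{Ge} has recently used
to study volume growth.

\begin{proof}[Proof of Theorems~\ref{thm:main} and \ref{thm:map}]
Since $c_{\mathrm{id}}(\alpha)=n$ for $\omega\in\K_\alpha$, we only need to prove
Theorem~\ref{thm:map}. Choose $\delta=\delta(\eps)\in(0,\frac1{20}]$ with
$\frac1{2(1-10\delta)}\leq\frac12+\eps$, and set
\[
C_\eps=\delta^{-2}e^{120/\delta^2},\qquad
q=\frac{\tau_\beta}{1-\delta}+C_\eps\Bigl(\frac k{V_\beta}\Bigr)^{\frac1d},\qquad
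R=\frac{\sqrt{6d}}{\delta},\qquad t=\frac12\log\frac1\delta.
\]

Let $\nu=\omega^n/\int_M\omega^n$, where $n=\dim_{\mathbb C}M$. Outside a proper
analytic subset of $M$, the map $\Phi$ is a holomorphic submersion. Hence
$\Phi_*\nu$ has an integrable density $h$ with respect to a fixed smooth volume
form on $Y$. Choose a smooth positive volume form $\mu$ of mass one whose density
$h'$ satisfies $\|h-h'\|_{L^1}\leq\delta/2$. On $Z=\{h>2h'\}$ we have
$h\leq2(h-h')$, so $\Phi_*\nu(Z)\leq\delta$. Put $G=\Phi^{-1}(Y\setminus Z)$, and
equip $Y$ with the metric $\theta\in\K_{q\beta}$ that
Proposition~\ref{prop:spread} provides for $\mu$. For every $z\in Y$,
\[
\nu(G_z)\leq2\mu\bigl(B(z,R)\bigr)
\leq\frac{2e^{120d/\delta^2}}{(\delta C_\eps)^dk}=\frac{2\delta^d}k\leq\frac{2\delta}k.
\]
This is condition (b) of Lemma~\ref{lem:average}.

Define $F(x,z)=\sqrt{p_t(\Phi(x),z)}$, using the heat kernel of $g_\theta$. By
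Lemma~\ref{lem:heat}(i), the mass of $F(x,\cdot)^2\dd v_\theta$ outside
$B(\Phi(x),R)$ is at most $6d\,\delta^{-1/3}R^{-2}=\delta^{5/3}$. So condition
(a) holds as well. Each $F(\cdot,z)$ is the pullback of a smooth function on $Y$.
It is bounded, and away from the indeterminacy locus it is smooth with
$|\dd_xF|^2$ at most a constant times the integrable function
$\tr_\omega\Phi^*\theta$. That locus has real codimension at least four, so
$F(\cdot,z)\in H^1(M)$.

Let $e_1,\ldots,e_{2n}$ be an orthonormal basis of $T_xM$ at a point where $\Phi$
is holomorphic. By Lemma~\ref{lem:heat}(ii),
\[
\int_Y|\dd_xF|^2\,\dd v_\theta
\leq\frac1{4(1-\delta)}\sum_{i=1}^{2n}|\dd\Phi(e_i)|_{g_\theta}^2
=\frac{\tr_\omega\Phi^*\theta}{2(1-\delta)}.
\]
Since $\theta\in\K_{q\beta}$, we have
$\int_M\tr_\omega\Phi^*\theta\,\dd\nu=q\,c_\Phi(\beta)$.
Lemma~\ref{lem:average} and the inequality $(1-\delta)^2(1-8\delta)\geq1-10\delta$ now give
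\[
\lambda_k(M,\omega)\leq\frac{q\,c_\Phi(\beta)}{2(1-\delta)(1-8\delta)}
\leq\frac{c_\Phi(\beta)}{2(1-10\delta)}
\left[\tau_\beta+C_\eps\Bigl(\frac k{V_\beta}\Bigr)^{\frac1d}\right].
\]
As $\frac1{2(1-10\delta)}\leq\min\{\frac12+\eps,1\}$, this proves both theorems.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sign}]
Let $\alpha=[\omega]$ and $\eps=\frac12$. In case (i), $\tau_\alpha=0$ and
Theorem~\ref{thm:main} applies. In case (ii), put $s=(k/V)^{1/n}$ and consider
the K\"ahler class $\beta=s\alpha-2\pi c_1(M)$. Then $\tau_\beta\leq1$. Since
intersection numbers of nef classes are nonnegative, $V_\beta\geq s^nV=k$ and
$c_{\mathrm{id}}(\beta)=ns+\frac12|\bar S|$. Theorem~\ref{thm:map} gives
$\lambda_k\leq(1+C_{1/2})\bigl(ns+\frac12|\bar S|\bigr)$.
\end{proof}

\begin{remark}\label{rem:sharp}
\upshape
Both terms in Theorem~\ref{thm:main} have the right size. By Weyl's law,
$\lambda_k\sim4\pi(n!)^{1/n}(k/V_\alpha)^{1/n}$ for each metric, and
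$(n!)^{1/n}\geq n/e$. So the second term can be improved by at most a constant factor.

For the first term, let $M_j$ be a tower of finite normal coverings of a compact
quotient of the complex $n$-ball, with injectivity radii tending to infinity.
Normalize the metrics by $\Ric\omega=-\omega$, so that $\tau_\alpha=1$. The
spectrum of the ball then begins at $b_n=\frac{n^2}{2(n+1)}$. Fix
$0<\lambda<b_n$, and let $k_j$ be the number of eigenvalues of $M_j$ in
$[0,\lambda]$. The normalized counting functions of such a tower converge to
that of the universal cover \cite{Don}, so $k_j/\Vol(M_j)\to0$. On the other hand,
$\lambda_{k_j}(M_j)>\lambda$. Hence an inequality
$\lambda_k\leq an\tau_\alpha+C(n)(k/V_\alpha)^{1/n}$ can hold in dimension $n$
only if $a\geq\frac n{2(n+1)}$. In particular, no $a<\frac12$ works in all dimensions.
\end{remark}

\begin{remark}
\upshape
A holomorphic map to $\CP^N$ with $d$-dimensional image, followed by a generic
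linear projection, gives a surjection onto $Y=\CP^d$. For
$\beta=2\pi c_1(\mathcal O(1))$ we have $\tau_\beta=0$ and $V_\beta=(2\pi)^d/d!$.
So Theorem~\ref{thm:map} contains \cite[Theorem 2]{Yuan} up to an absolute
factor. In this special case the numerical constant in \cite{Yuan} is much
smaller than ours, which we have not tried to optimize.
\end{remark}

\section{Sharp genus term on Riemann surfaces}

For $n=1$, Remark~\ref{rem:sharp} leaves room to lower the coefficient
$\frac12$ to $\frac14$. We achieve this by replacing the heat kernel with the
exponential kernel of Besson, Courtois, and Gallot \cite{BCG}.

\begin{lemma}\label{lem:exp}
For each $0<\delta<1$ there is $R=R(\delta)\geq\sqrt{12}$ with the following
property. Every closed surface $(Y,g)$ of curvature at least $-1$ admits a
Lipschitz function $F$ on $Y\times Y$ such that, for every $x\in Y$,
\[
\int_YF(x,\cdot)^2\dd v=1,\qquad
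\int_{Y\setminus B(x,R)}F(x,\cdot)^2\dd v\leq\delta,\qquad
\int_Y|\dd_xF(x,\cdot)|^2\dd v\leq\frac{(1+\delta)^2}4.
\]
\end{lemma}

\begin{proof}
Let $u(x,z)=e^{-\frac{1+\delta}2\rho(x,z)}$, $N(x)=\|u(x,\cdot)\|_{L^2}$ and
$F=u/N$. The function $u$ is Lipschitz, and the cut locus of $x$ has measure
zero, so we may differentiate in $x$ under the integral sign. For $\xi\in T_xY$,
we find that $\partial_\xi F$ is the component of $N^{-1}\partial_\xi u$ orthogonal
to $F(x,\cdot)$ in $L^2(Y)$. Since $|\dd_xu|=\frac{1+\delta}2u$ for almost every
$z$, the third assertion follows.

For the second, note that $N(x)^2\geq e^{-2}\Vol B(x,1)$. The Bishop--Gromov
inequality gives $\Vol B(x,r)\leq e^r\Vol B(x,1)$ for $r\geq1$. Therefore
\[
\int_{Y\setminus B(x,R)}F(x,\cdot)^2\dd v
\leq\frac{1+\delta}{N(x)^2}\int_R^\infty e^{-(1+\delta)r}\Vol B(x,r)\,\dd r
\leq\frac{2e^2}{\delta}e^{-\delta R},
\]
which is at most $\delta$ once $R$ is large in terms of $\delta$.
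\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:surface}]
A metric on a closed oriented surface $\Sigma$ of genus $\gamma\geq1$ is
K\"ahler for the complex structure it defines. Let $\omega$ be its area form and
$\alpha=[\omega]$. Then $V_\alpha$ is the area, and
$\tau_\alpha V_\alpha=4\pi(\gamma-1)$ by the Gauss--Bonnet theorem. Fix
$0<\delta<\frac18$, take $R=R(\delta)$ from Lemma~\ref{lem:exp}, and set
\[
q=\frac{\tau_\alpha}{1-\delta}+\frac{e^{20R^2}}{\delta^2}\,\frac k{V_\alpha}.
\]
Apply Proposition~\ref{prop:spread} with $\mu=\omega/V_\alpha$. We obtain a
conformal metric $\theta$ of area $qV_\alpha$ and curvature at least $-1$, in
which every ball of radius $R$ has $\mu$-measure at most $\delta/k$. Let $F$ be
the function given by Lemma~\ref{lem:exp} for $g_\theta$. The hypotheses of
Lemma~\ref{lem:average} hold with $M=(\Sigma,g_\omega)$, $Y=(\Sigma,g_\theta)$,
$\Phi=\mathrm{id}$ and $G=\Sigma$. The Dirichlet integral is conformally
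invariant, so it may be computed with $g_\theta$. Thus
\[
(1-8\delta)\,\lambda_k(\Sigma,\omega)\,V_\alpha\leq\frac{(1+\delta)^2}4\,qV_\alpha
=\frac{(1+\delta)^2}{1-\delta}\,\pi(\gamma-1)+\frac{(1+\delta)^2e^{20R^2}}{4\delta^2}\,k.
\]
Choosing $\delta$ small in terms of $\eps$ proves the stated inequality. It follows that
$\limsup_{\gamma\to\infty}\Lambda_k(\gamma)/\gamma\leq\pi$.

By Hide and Magee \cite{HM} (see also \cite{WZZ}), the supremum of $\lambda_1$
over closed hyperbolic surfaces of genus $\gamma$ tends to $\frac14$ as
$\gamma\to\infty$. These surfaces have area $4\pi(\gamma-1)$, so
$\Lambda_k(\gamma)\geq\Lambda_1(\gamma)\geq(\pi-o(1))\gamma$. This completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Aubin} T.~Aubin, \emph{\'Equations du type Monge--Amp\`ere sur les
vari\'et\'es k\"ahl\'eriennes compactes}, Bull. Sci. Math. (2) 102 (1978), 63--95.

\bibitem{BCG} G.~Besson, G.~Courtois, and S.~Gallot, \emph{Volume et entropie
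minimale des espaces localement sym\'etriques}, Invent. Math. 103 (1991), 417--445.

\bibitem{BLY} J.-P.~Bourguignon, P.~Li, and S.-T.~Yau, \emph{Upper bound for the
first eigenvalue of algebraic submanifolds}, Comment. Math. Helv. 69 (1994), 199--207.

\bibitem{Buser} P.~Buser, \emph{Beispiele f\"ur $\lambda_1$ auf kompakten
Mannigfaltigkeiten}, Math. Z. 165 (1979), 107--133.

\bibitem{DDGHKZ} J.-P.~Demailly, S.~Dinew, V.~Guedj, H.~H.~Pham, S.~Ko{\l}odziej,
and A.~Zeriahi, \emph{H\"older continuous solutions to Monge--Amp\`ere equations},
J. Eur. Math. Soc. 16 (2014), 619--647.

\bibitem{DPS} J.-P.~Demailly, T.~Peternell, and M.~Schneider, \emph{K\"ahler
manifolds with numerically effective Ricci class}, Compositio Math. 89 (1993), 217--240.

\bibitem{Don} H.~Donnelly, \emph{On the spectrum of towers}, Proc. Amer. Math.
Soc. 87 (1983), 322--329.

\bibitem{Ge} J.~Ge, \emph{Heat kernel geometry and Gromov's volume growth
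conjecture}, arXiv:2608.13553.

\bibitem{GT} D.~Gilbarg and N.~S.~Trudinger, Elliptic Partial Differential
Equations of Second Order, second edition, Springer, Berlin, 1983.

\bibitem{GZ} V.~Guedj and A.~Zeriahi, \emph{The weighted Monge--Amp\`ere energy of
quasiplurisubharmonic functions}, J. Funct. Anal. 250 (2007), 442--482.

\bibitem{Has} A.~Hassannezhad, \emph{Conformal upper bounds for the eigenvalues of
the Laplacian and Steklov problem}, J. Funct. Anal. 261 (2011), 3419--3436.

\bibitem{Hersch} J.~Hersch, \emph{Quatre propri\'et\'es isop\'erim\'etriques de
membranes sph\'eriques homog\`enes}, C. R. Acad. Sci. Paris S\'er. A-B 270 (1970),
A1645--A1648.

\bibitem{HM} W.~Hide and M.~Magee, \emph{Near optimal spectral gaps for hyperbolic
surfaces}, Ann. of Math. (2) 198 (2023), 791--824.

\bibitem{KV} M.~Karpukhin and D.~Vinokurov, \emph{The first eigenvalue of the
Laplacian on orientable surfaces}, Math. Z. 301 (2022), 2733--2746.

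\bibitem{K20} G.~Kokarev, \emph{Bounds for Laplace eigenvalues of K\"ahler
metrics}, Adv. Math. 365 (2020), 107061.

\bibitem{Kol} S.~Ko{\l}odziej, \emph{H\"older continuity of solutions to the
complex Monge--Amp\`ere equation with the right-hand side in $L^p$: the case of
compact K\"ahler manifolds}, Math. Ann. 342 (2008), 379--386.

\bibitem{K93} N.~Korevaar, \emph{Upper bounds for eigenvalues of conformal
metrics}, J. Differential Geom. 37 (1993), 73--93.

\bibitem{Kro} P.~Kr\"oger, \emph{Upper bounds for the Neumann eigenvalues on a
bounded domain in Euclidean space}, J. Funct. Anal. 106 (1992), 353--357.

\bibitem{Kwong} K.-K.~Kwong, \emph{An improved volume bound under Ricci and scalar
curvature lower bounds}, arXiv:2608.19196.

\bibitem{LY80} P.~Li and S.-T.~Yau, \emph{Estimates of eigenvalues of a compact
Riemannian manifold}, Proc. Sympos. Pure Math. 36, Amer. Math. Soc., 1980, 205--239.

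\bibitem{Lu} Y.-C.~Lu, \emph{Holomorphic mappings of complex manifolds},
J. Differential Geom. 2 (1968), 299--312.

\bibitem{Ros} A.~Ros, \emph{First eigenvalue of the Laplacian on compact surfaces
for large genera}, arXiv:2211.15172.

\bibitem{Rub} Y.~A.~Rubinstein, \emph{Some discretizations of geometric evolution
equations and the Ricci iteration on the space of K\"ahler metrics}, Adv. Math.
218 (2008), 1526--1565.

\bibitem{Wang} F.-Y.~Wang, \emph{Logarithmic Sobolev inequalities on noncompact
Riemannian manifolds}, Probab. Theory Related Fields 109 (1997), 417--424.

\bibitem{WZZ} Y.~Wu, H.~Zhang, and X.~Zhu, \emph{Degenerating hyperbolic surfaces
and spectral gaps for large genus}, arXiv:2201.03056.

\bibitem{YY} P.~C.~Yang and S.-T.~Yau, \emph{Eigenvalues of the Laplacian of
compact Riemann surfaces and minimal submanifolds}, Ann. Scuola Norm. Sup. Pisa
Cl. Sci. (4) 7 (1980), 55--63.

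\bibitem{Yau78} S.-T.~Yau, \emph{On the Ricci curvature of a compact K\"ahler
manifold and the complex Monge--Amp\`ere equation, I}, Comm. Pure Appl. Math. 31
(1978), 339--411.

\bibitem{Y} S.-T.~Yau, \emph{An application of eigenvalue estimate to algebraic
curves defined by congruence subgroups}, Math. Res. Lett. 3 (1996), 167--172.

\bibitem{Yuan} Y.~Yuan, \emph{Upper bounds of the Laplace spectrum on compact
K\"ahler manifolds}, arXiv:2609.15593.

\bibitem{Z} A.~Zeriahi, \emph{Volume and capacity of sublevel sets of a Lelong
class of plurisubharmonic functions}, Indiana Univ. Math. J. 50 (2001), 671--703.

\end{thebibliography}
\end{document}
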